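# The j-function and period maps are not definable from Pfaffian functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which solutions of linear differential systems with algebraic coefficients are locally definable in the Pfaffian closure of the real field. The answer depends on the real form of the differential Galois group. It follows that the modular function $j$ is not definable there on any open set, which settles a question raised by Binyamini and Novikov. The same holds for every nonconstant period map. The criterion extends to the structure obtained by first adjoining all restricted analytic functions of $k$ variables. This gives an analogue of Hilbert's thirteenth problem for hyperelliptic integrals.

## 1. Introduction

### The problem and earlier results

Sets definable from Pfaffian functions satisfy strong effective finiteness and point-counting theorems. For Diophantine applications one wants to know whether modular functions and period maps belong to this class. Binyamini and Novikov [BN] wrote: "we have no reason to believe that the $j$-function is Pfaffian (or definable from Pfaffian functions)."

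The best earlier results concern Pfaffian *chains*.

- Freitag [F] proved that $\operatorname{Re}j$ and $\operatorname{Im}j$ are not both algebraic over a Pfaffian chain.
- Kesting [Ke] treated $x\mapsto j(ix)$ and chains over the real exponential field.
- Freitag, Jimenez and Nagloo [FJN] gave a Galois criterion for an equation internal to the constants, such as a linear equation, to have a generic solution in a *complex* Pfaffian chain. They note that their methods seem to have no direct consequence for real and imaginary parts.

Definability is a much weaker requirement, since it allows inverse functions, implicit functions and quantifiers. In fact $j(ix)$ is definable in the Pfaffian closure (Jones, Kirby and Speissegger, as reported in [Ke]), although it lies in no chain. So the complex differential equation of $j$ cannot by itself obstruct definability. We show that the obstruction lies in the real form of the Galois group.

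### Results

Let $\mathcal R_k$ be the real field expanded by all restricted analytic functions of at most $k$ real variables. Let $\mathcal P_k$ be its Pfaffian closure [S]. Thus $\mathcal P_0$ is the Pfaffian closure of the real field, and it contains Wilkie's structure $\mathbb R_{\rm Pfaff}$. Parameters are allowed, and $\mathbb C$ is identified with $\mathbb R^2$. A function is *somewhere definable* if its restriction to some open ball is definable, and *nowhere definable* otherwise.

**Theorem 1.** *Each of $\operatorname{Re}j$ and $\operatorname{Im}j$ is nowhere definable in $\mathcal P_0$, and even in $\mathcal P_1$.*

This follows from a general criterion. Let $B\subset\mathbb R^n$ be a ball with coordinates $x$, and let $M$ be the fraction field of the ring of real analytic functions on $B$. A *Nash* function is an analytic function that is algebraic over $\mathbb R(x)$. Let $Y$ be an invertible real analytic matrix with
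$$\partial_iY=A_iY\qquad(1\le i\le n),$$
where the $A_i$ have entries in a finite extension $F_0\subset M$ of $\mathbb R(x)$. Put $L=F_0(Y)$. The *real Galois algebra* $\mathfrak g$ is the Lie algebra of $F_0$-derivations of $L$ that commute with the $\partial_i$.

For a simple quotient $\pi:\mathfrak g\to\mathfrak s$, fix a basis of $\mathfrak s$ and an invertible matrix $Z$ over $L$ with
$$DZ=Z\cdot\operatorname{ad}(\pi D)\qquad(D\in\mathfrak g).$$
Such an *adjoint matrix* exists by Lemma 5. We say that $\mathfrak s$ *comes from $k$ variables* on a ball $B'\subset B$ if
$$Z=Q\cdot(\Phi\circ v)\quad\text{on }B',$$
where $Q$ is an invertible Nash matrix, $v:B'\to\mathbb R^k$ is Nash, and $\Phi$ is analytic. This never happens for $k=0$, because $Z$ is not algebraic.

**Theorem 2.** *Let $f$ be a finite tuple from $L$, and let $\mathfrak n$ be the largest ideal of $\mathfrak g$ that kills $f$. The following are equivalent.*

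1. *$f$ is somewhere definable in $\mathcal P_k$.*
2. *There is a ball on which every simple quotient of $\mathfrak g/\mathfrak n$ not isomorphic to $\mathfrak{sl}_2(\mathbb R)$ comes from $k$ variables.*

*In particular, $f$ is somewhere definable in $\mathcal P_0$ if and only if every simple quotient of $\mathfrak g/\mathfrak n$ is isomorphic to $\mathfrak{sl}_2(\mathbb R)$.*

The real Lie algebras $\mathfrak{so}(3)$ and $\mathfrak{sl}_2(\mathbb C)$ fail the last test, although their complexifications pass the test of [FJN].

**Theorem 3.** *(a) Let $f$ be a holomorphic function in the Picard–Vessiot field of a linear system with coefficients algebraic over $\mathbb C(z_1,\dots,z_n)$. If $f$ is Liouvillian, it is somewhere definable in $\mathcal P_0$. Otherwise it is nowhere definable in $\mathcal P_1$.*

*(b) A nonconstant local period map of a polarized variation of $\mathbb Z$-Hodge structure on a smooth connected quasi-projective variety is nowhere definable in $\mathcal P_1$.*

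For example, the Airy function and the Bessel function $J_0$ are definable in $\mathcal P_0$ on suitable real intervals, but on no complex disc.

**Theorem 4.** *Let $n\ge1$. Let $p\in\mathbb R[t]$ be squarefree, zero at $0$ and $1$, and positive on $(0,1)$. Suppose $n+\deg p=2g+1\ge5$, and put*
$$h(x_1,\dots,x_n)=\int_0^1\frac{dt}{\sqrt{p(t)(x_1-t)\cdots(x_n-t)}}.$$
*On $(1,\infty)^n$, the function $h$ is nowhere definable in $\mathcal P_{n-1}$. As a function of $n$ complex variables, it is nowhere definable in $\mathcal P_{2n-1}$.*

Consequently $\mathcal P_0\subsetneq\mathcal P_1\subsetneq\mathcal P_2\subsetneq\cdots$. Also, on no open set is $h$ a superposition of analytic functions of $n-1$ variables and algebraic functions of any number of variables. This remains true if implicit functions and quadratures are allowed.

For comparison, Ostrowski [O] obtained a non-superposable function of two variables from differential transcendence. Stepanova [St] constructed differentially algebraic functions of two variables that are not superpositions of addition and analytic functions of one variable. Randriambololona [R] proved $\mathcal R_k\ne\mathcal R_{k+1}$ by diagonalization. To our knowledge, no earlier example was a period, and none covered Pfaffian closures. Since algebraic functions are free here, Theorem 4 says nothing about the algebraic form of Hilbert's problem.

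### Method

Dreyfus and Rivoal [DR, Proposition 1], following Fresán and Jossen [FJ], show by a commutator argument that a simple Galois group cannot be shared among several Picard–Vessiot fields. One of the fields must carry all of it. Proposition 10 transfers this argument to arbitrary analytic functions of $k$ variables, evaluated at arbitrary, implicitly defined arguments. The Pfaffian steps are handled by a similar principle: the only simple algebra that such a step can cut down is $\mathfrak{sl}_2(\mathbb R)$.

The use of Kähler differentials comes from Ax [A], and the use of connection forms from [BCFN]. Combining model completeness with differential algebra to prove non-definability goes back to Bianconi [Bi].

## 2. Preliminaries

### 2.1. O-minimal facts

**(O1)** The structure $\mathcal R_k$ is model complete (Gabrielov [G]; see [R, §2]). Thus every definable set is a finite union of coordinate projections of definable sets
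$$S=\{z\in O: H_1=\dots=H_a=0,\ H'_1>0,\dots,H'_b>0\}.$$
Here $O$ is open, and the $H_i,H_i'$ belong to the ring $\mathcal A$ generated over $\mathbb R$ by the coordinates and by analytic functions on $O$ of at most $k$ of the coordinates.

**(O2)** The structure $\mathcal R_k$ has analytic cell decomposition. Indeed, by Tamm's theorem (see [DM]), the analytic locus of a globally subanalytic function is its $C^m$ locus for some finite $m$. Hence $\mathcal P_k$ also has analytic cell decomposition [LS1].

**(O3)** By Lion and Speissegger [LS2, Main Theorem and Corollary 1], every $\mathcal P_k$-definable set is a finite union of coordinate projections of sets $X\cap V_l$. Here $X$ is $\mathcal R_k$-definable and $V_0\supset\dots\supset V_l$ is a nested Rolle leaf over $\mathcal R_k$. We use only these properties:

- $V_0$ is an $\mathcal R_k$-definable $C^2$ manifold.
- $V_j$ is a submanifold of codimension one in $V_{j-1}$.
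- $V_j$ is an integral manifold of $\mathcal T_j$, where $TV_0=\mathcal T_0\supset\dots\supset\mathcal T_l$ are $\mathcal R_k$-definable $C^1$ distributions on $V_0$.

An integral manifold is one whose tangent spaces equal the distribution.

**(O4)** Let $\eta$ be an analytic function from an open box $O$ to an open interval $O'$. Suppose $\nabla\eta=G(x,\eta)$, with $G$ analytic and $\mathcal P_k$-definable on $O\times O'$. Then the graph of $\eta$ is a Rolle leaf, so $\eta$ is $\mathcal P_k$-definable [S].

### 2.2. Galois facts

Let $F$ be the algebraic closure of $\mathbb R(x)$ in $L$. Then $L(i)/F(i)$ is a Picard–Vessiot extension. Its Galois group is connected, with Lie algebra $\mathfrak g_{\mathbb C}=\mathfrak g\otimes\mathbb C$, and $\dim\mathfrak g=\operatorname{trdeg}(L/F)$. See [PS, Chapter 1 and Appendix D].

The map $D\mapsto C_D=Y^{-1}DY$ embeds $\mathfrak g$ in a real matrix algebra. So a basis $D_1,\dots,D_r$ of $\mathfrak g$ is also an $L$-basis of $\operatorname{Der}_F(L)$. In particular, $F$ is the set of elements killed by $\mathfrak g$. Shrinking $B$ changes neither $L$ nor $\mathfrak g$.

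**Lemma 5.** *Every simple quotient $\pi$ has an adjoint matrix $Z$, and $\partial_iZ=\Gamma_iZ$ with $\Gamma_i$ over $F$. For simple quotients $\pi_1,\dots,\pi_m$, an element of $L$ killed by $\bigcap\ker\pi_\nu$ is algebraic over $F(Z_1,\dots,Z_m)$.*

*Proof.* Let $\mathcal V$ be the $L$-span of the matrices $YC_{D'}Y^{-1}$ with $D'\in\mathfrak g$. Let $\mathcal W$ be the span of those with $D'\in\ker\pi$. Since
$$D(YC_{D'}Y^{-1})=YC_{[D,D']}Y^{-1},$$
both spaces are stable under $\mathfrak g$. Their reduced echelon bases are therefore killed by $\mathfrak g$, so both spaces are defined over $F$.

Lift the basis of $\mathfrak s$ to elements $D'$. Express the classes of the matrices $YC_{D'}Y^{-1}$ in a basis of $\mathcal V/\mathcal W$ defined over $F$. The resulting columns form an adjoint matrix $Z$. The matrices $(\partial_iZ)Z^{-1}$ are killed by $\mathfrak g$, so they have entries in $F$.

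Finally, $\operatorname{ad}$ is faithful on a simple algebra. Hence the $F$-derivations of $L$ killing all the $Z_\nu$ form $L\otimes\bigcap\ker\pi_\nu$. This gives the last assertion. ∎

We also use Lie's theorem that $\mathfrak{sl}_2(\mathbb R)$ is the only real simple Lie algebra with a subalgebra of codimension one (see [H]).

### 2.3. Kähler differentials

Let $\Omega=\Omega_{M/\mathbb R}$. We write $d$ for the Kähler differential and $d^{\rm an}$ for the ordinary one. For a subfield $K\supset\mathbb R$, the map $M\otimes_K\Omega_{K/\mathbb R}\to\Omega$ is injective.

Let $\iota_i$ be contraction with $\partial_i$, and let $\mathcal L_i=\iota_id+d\iota_i$ be the Lie derivative. Put
$$I=\bigcap_i\ker\iota_i\subset\Omega,\qquad \delta a=da-\sum_i(\partial_ia)\,dx_i\in I.$$
Call an $M$-subspace $J\subset I$ *integrable* if $dJ\subset J\wedge\Omega$. It suffices to check this on generators. An integrable $J$ is stable under every $\mathcal L_i$, because $\mathcal L_i=\iota_id$ on $I$.

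**Lemma 6.** *Let $K$ be a field with some derivations, and let $V$ be a $K$-vector space with corresponding additive operators obeying the Leibniz rule. If elements of $V$ are killed by these operators and are independent over the constants of $K$, then they are independent over $K$.*

*Proof.* Take a shortest relation, normalize one coefficient to $1$, and apply the operators. All the coefficients must be constants. ∎

Let $dx_1,\dots,dx_n,\theta^1,\dots,\theta^r$ be the basis of $\Omega_{L/\mathbb R}$ dual to $\partial_1,\dots,\partial_n,D_1,\dots,D_r$. Write $[D_\beta,D_\gamma]=\sum_\alpha c^\alpha_{\beta\gamma}D_\alpha$. Then $\theta^\alpha\in I$, $\mathcal L_i\theta^\alpha=0$, and
$$d\theta^\alpha=-\sum_{\beta<\gamma}c^\alpha_{\beta\gamma}\,\theta^\beta\wedge\theta^\gamma,\qquad \delta a=\sum_\alpha(D_\alpha a)\,\theta^\alpha\quad(a\in L).\tag{1}$$
For $w\in\mathfrak g^*$, put $\theta_w=\sum w(D_\alpha)\theta^\alpha$. For $J\subset I$, let $\mathfrak g(J)\subset\mathfrak g$ be the annihilator of $\{w:\theta_w\in J\}$.

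**Lemma 7.** *Let $J\subset J'$ be integrable.*

1. *$\mathfrak g(J)$ is a subalgebra.*
2. *If $a\in L$ and $\delta a\in J$, then $\mathfrak g(J)$ kills $a$.*
3. *$\dim_{\mathbb R}\mathfrak g(J)/\mathfrak g(J')\le\dim_MJ'/J$.*

*Proof.* Choose the basis so that $D_{m+1},\dots,D_r$ span $\mathfrak g(J)$. Then $\theta^1,\dots,\theta^m\in J$. By Lemma 6, the remaining $\theta^\alpha$ are $M$-independent in $\Omega/J$. This gives assertion 3 and, by (1), assertion 2.

For $\alpha\le m$, the form $d\theta^\alpha$ vanishes in $\Lambda^2(\Omega/J)$. Hence $c^\alpha_{\beta\gamma}=0$ for $\beta,\gamma>m$, which is assertion 1. ∎

Now let $u$ be a $k$-tuple from $M$. Choose a maximal functionally independent subfamily $v_1,\dots,v_s$. Complete it to $v_1,\dots,v_n\in M$ with nonzero Jacobian. Let $\xi_1,\dots,\xi_n\in\sum M\partial_i$ be the dual derivations $\partial/\partial v_\alpha$, which commute. Define
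$$E_u=\{e\in M:\xi_{s+1}e=\dots=\xi_ne=0\},\qquad I_u=I\cap M\,dE_u.$$
The field $E_u$ contains every analytic function of $u$ and is stable under the $\xi_\alpha$. The space $I_u$ is spanned by the forms
$$\delta^ve=de-\sum_{\alpha\le s}(\xi_\alpha e)\,dv_\alpha\qquad(e\in E_u).$$
It is integrable, since $d(\delta^ve)=-\sum_{\alpha\le s}\delta^v(\xi_\alpha e)\wedge dv_\alpha$.

## 3. From definability to differentials

Let $t:B\to O\subset\mathbb R^m$ be analytic, and let $z$ be the coordinates on $O$. To a covector $\omega=\sum\omega_\alpha(x)\,d^{\rm an}z_\alpha$ along $t$, associate
$$\omega^\sharp=\sum\omega_\alpha\,dt_\alpha\in\Omega,$$
and do the same for 2-forms. For $G$ analytic on $O$, put
$$\delta_tG=d(G\circ t)-(d^{\rm an}G)^\sharp\in I.$$

**Lemma 8.** *Suppose $G$ is analytic and $\mathcal R_k$-definable. After shrinking $B$, we have $\delta_tG\in I_{u_1}+\dots+I_{u_q}$ for some $k$-tuples $u_\nu$.*

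*Proof.* Apply (O1) to the graph of $G$. Use definable choice and analytic cell decomposition in $\mathbb R_{\rm an}$, and shrink $B$. Then $(t,G\circ t)$ lifts to an analytic map $\tau:B\to S$, where $S$ is as in (O1) and projects into the graph of $G$.

We make the equations of $S$ nonsingular by a standard argument. Let
$$\mathfrak p=\{H\in\mathcal A:H\circ\tau=0\}.$$
Choose $P_1,\dots,P_c\in\mathfrak p$ whose gradients along $\tau$ form an $M$-basis of the span of all gradients of elements of $\mathfrak p$. After shrinking $B$, these gradients are independent at every point. Then $V=\{P_1=\dots=P_c=0\}$ is a manifold near $\tau(B)$.

Cramer's rule gives vector fields with coefficients in $\mathcal A$ that kill the $P_i$ and span $TV$ near $\tau(B)$. By the choice of the $P_i$, they preserve $\mathfrak p$. So every element of $\mathfrak p$ vanishes to infinite order on $V$ along $\tau(B)$. By analyticity it vanishes on $V$ nearby. Hence $V\subset S$ near $\tau(B)$.

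Let $y$ be the value coordinate of the graph. The covector $d^{\rm an}y-d^{\rm an}G$ kills $TV$, so along $\tau$ it equals $\sum m_i\,d^{\rm an}P_i$ with $m_i\in M$. Apply $\sharp$ and use $P_i\circ\tau=0$. This gives
$$\delta_tG=-\sum m_i\,\delta_\tau P_i.$$
Finally, $\delta_\tau$ is a derivation on $\mathcal A$. It kills the coordinates, and it sends an analytic function of $k$ coordinates into $I_u$, where $u$ consists of the corresponding components of $\tau$. ∎

**Proposition 9.** *Let $f$ be an analytic tuple that is definable in $\mathcal P_k$ on $B$. After shrinking $B$, there are $k$-tuples $u_1,\dots,u_q$ and integrable spaces*
$$I_{u_1}+\dots+I_{u_q}=J_0\subset J_1\subset\dots\subset J_l$$
*such that $\dim J_j/J_{j-1}\le1$ and every component of $\delta f$ lies in $J_l$.*

*Proof.* By (O2), (O3) and definable choice, on a smaller ball the map $(x,f(x))$ lifts to a definable analytic map $\sigma:B\to X\cap V_l$. Here $X\cap V_l$ projects into the graph of $f$.

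Among the $\mathcal R_k$-definable sets that contain the image of some subball, choose one, $C$, of least dimension. In any finite $\mathcal R_k$-definable partition of $C$, some piece again contains the image of a subball, and that piece has the same dimension. So we may assume:

- $C\subset X\cap V_0$ is an analytic cell containing $\sigma(B)$;
- the spaces $\mathcal T_j\cap TC$ have constant dimension;
- the flag formed by these spaces is cut out by analytic $\mathcal R_k$-definable 1-forms.

We claim that $V_j\cap C$ is an integral manifold of $\mathcal T_j\cap TC$. This holds for $j=0$. Suppose it holds for $j-1$. If the distribution drops in dimension at step $j$, then $V_j$ meets $V_{j-1}\cap C$ transversally inside $V_{j-1}$. If it does not drop, then $V_{j-1}\cap C$ is tangent to $\mathcal T_j$. In that case, uniqueness for ordinary differential equations shows that $V_j\cap C$ is open in $V_{j-1}\cap C$. The claim follows in both cases.

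Delete repetitions from the flag and renumber. Identify $C$ with an open set $O\subset\mathbb R^m$ by a coordinate projection, and let $t$ correspond to $\sigma$. The $j$-th distribution is now $\ker\omega_1\cap\dots\cap\ker\omega_j$, for independent analytic $\mathcal R_k$-definable forms $\omega_j$ on $O$. There are also analytic $\mathcal R_k$-definable maps $a,b$ on $O$ with $a\circ t=x$ and $b\circ t=f$. We have three facts.

(i) $t^*\omega_j=0$.

(ii) Along $t$, the form $d^{\rm an}\omega_j$ lies in the ideal generated by $\omega_1,\dots,\omega_j$. Indeed, an integral manifold of the $j$-th distribution passes through each $t(x)$.

(iii) Along $t$, the components of $d^{\rm an}b-\sum_i\partial_if(x)\,d^{\rm an}a_i$ lie in the span of $\omega_1,\dots,\omega_l$. Indeed, $b=f\circ a$ on the last integral manifold.

By Lemma 8, choose $J_0=\sum I_{u_\nu}$ containing $\delta_tG$ for each component $G$ of $a$ and $b$ and each coefficient $G$ of the $\omega_j$. Put
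$$J_j=J_0+M\omega_1^\sharp+\dots+M\omega_j^\sharp.$$
By (i), $J_j\subset I$. If $\omega_j=\sum G_\alpha\,d^{\rm an}z_\alpha$, then
$$d(\omega_j^\sharp)=\sum\delta_tG_\alpha\wedge dt_\alpha+(d^{\rm an}\omega_j)^\sharp.$$
So $J_j$ is integrable by (ii). Applying $\sharp$ to (iii) shows that the components of $\delta f$ lie in $J_l$. ∎

## 4. The commutator argument

**Proposition 10.** *For any tuples $u_1,\dots,u_q$, each $\mathfrak a_\nu=\mathfrak g(I_{u_\nu})$ is an ideal of $\mathfrak g$, and*
$$[\mathfrak a_1,[\mathfrak a_2,[\dots,\mathfrak a_q]]]\subset\mathfrak g(I_{u_1}+\dots+I_{u_q}).$$

*Proof.* The fields $E_{u_\nu}$ are not Picard–Vessiot fields, so we first construct a substitute for their joint Galois group.

Let $\mathcal U$ be a differential closure of $M(i)$ for $\partial_1,\dots,\partial_n$. Its field of constants is $\mathbb C$. Every finite system of differential polynomial equations over $\mathcal U$ that is solvable in an extension field is solvable in $\mathcal U$ [Mc].

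Let $\mathfrak L$ be the Lie algebra of $\mathbb C(x)$-derivations of $\mathcal U$ that commute with the $\partial_i$. For $D\in\mathfrak L$, the values $\theta^\alpha(D)$ are constants, because $\mathcal L_i\theta^\alpha=0$. So restriction to $L(i)$ is a Lie algebra homomorphism
$$\rho:\mathfrak L\to\mathfrak g_{\mathbb C},\qquad\rho(D)=\sum\theta^\alpha(D)D_\alpha.$$
Define $\widetilde I$, $\widetilde E_u$ and $\widetilde I_u$ as in §2.3, with $\mathcal U$ in place of $M$. The ring of differential operators $\mathcal D=\mathcal U[\partial_1,\dots,\partial_n]$ acts on $\widetilde I$ through Lie derivatives, and $\mathfrak L=\operatorname{Hom}_{\mathcal D}(\widetilde I,\mathcal U)$.

*Step 1: $\mathcal U$ is an injective $\mathcal D$-module.* We use Baer's criterion. Let $\psi$ be a homomorphism from a left ideal of $\mathcal D$ to $\mathcal U$. Since $\mathcal D$ is Noetherian, the ideal has finitely many generators $P_j$. Form the module
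$$\mathcal N=(\mathcal D\oplus\mathcal U)/\{(P,-\psi P)\},$$
and let $y$ and $\varepsilon$ be the classes of $(1,0)$ and $(0,1)$. Then $\varepsilon\ne0$, $\partial_i\varepsilon=0$ and $P_jy=\psi(P_j)\varepsilon$.

The ring $\operatorname{Sym}_{\mathcal U}(\mathcal N)/(\varepsilon-1)$ is a differential domain containing $\mathcal U$, in which the system $P_jy=\psi(P_j)$ has a solution. So this system has a solution $y_0\in\mathcal U$. The map $P\mapsto Py_0$ extends $\psi$.

*Step 2: for a $\mathcal D$-submodule $J\subset\widetilde I$ with annihilator $J^\perp\subset\mathfrak L$, the image $\rho(J^\perp)$ is the annihilator of $W=\{w\in\mathfrak g_{\mathbb C}^*:\theta_w\in J\}$.*

One inclusion is clear. Conversely, let $D_0\in\mathfrak g_{\mathbb C}$ annihilate $W$. By Lemma 6, the rule $\theta_w\mapsto w(D_0)$ defines a $\mathcal D$-linear map on the $\mathcal U$-span of the $\theta_w$ in $\widetilde I/J$. By Step 1 it extends to $\widetilde I/J$. The extension is an element of $J^\perp$ that maps to $D_0$.

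Taking $J=0$ shows that $\rho$ is surjective.

*Step 3: $\mathfrak N_u=\widetilde I_u^{\,\perp}$ is an ideal of $\mathfrak L$.* Put $\mathcal T=\sum\mathcal U\partial_i$. This space is closed under brackets and is normalized by $\mathfrak L$. An element of $\mathcal T$ that kills $v_1,\dots,v_n$ is zero. For $D\in\mathfrak L$, put
$$D^v=D-\sum_{\alpha=1}^nD(v_\alpha)\,\xi_\alpha.$$
This derivation kills every $v_\alpha$. The derivations $[D^v,\xi_\beta]$ and $[D^v,D'^v]-[D,D']^v$ lie in $\mathcal T$ and kill every $v_\alpha$, so they vanish.

It follows that $D^v$ preserves $\widetilde E_u$, and that $D\mapsto D^v|_{\widetilde E_u}$ is a Lie algebra homomorphism. For $e\in\widetilde E_u$ we have $D^ve=(\delta^ve)(D)$. So the kernel of this homomorphism is $\mathfrak N_u$.

*Step 4: $\rho(\mathfrak N_u)=\mathfrak g(I_u)\otimes\mathbb C$.* Apply Lemma 6 to $\xi_{s+1},\dots,\xi_n$. It shows that $M$ and $\widetilde E_u$ are linearly disjoint over $E_u$. Hence the map
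$$\mathcal U\otimes_M\Omega_{M/E_u}\longrightarrow\Omega_{\mathcal U/\widetilde E_u}$$
is injective. Since $1$ and $i$ are independent over $M$, for $w,w'\in\mathfrak g^*$ we get
$$\theta_w+i\theta_{w'}\in\widetilde I_u\iff\theta_w,\theta_{w'}\in I_u.$$
The space $\widetilde I_u$ is integrable by the computation in §2.3, so it is a $\mathcal D$-submodule. Now apply Step 2.

*Conclusion.* Since $\rho$ is surjective, Steps 3 and 4 show that each $\mathfrak a_\nu$ is an ideal. The iterated bracket of the ideals $\mathfrak N_{u_\nu}$ lies in their intersection, so it annihilates $\sum I_{u_\nu}$. Applying $\rho$ gives the stated inclusion. ∎

## 5. Making the arguments algebraic

The tuples $u_\nu$ may be transcendental. The next result replaces them by Nash maps.

**Proposition 11.** *Let $Z$ be an adjoint matrix for $\mathfrak s$. Suppose the entries of $\delta Z$ lie in $I_u$ for a $k$-tuple $u$. Then $\mathfrak s$ comes from $k$ variables near every point of a dense open subset of $B$.*

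*Proof.* The entries of $\delta Z$ lie in $M\,dE$ for some subfield $E\subset E_u$ that is finitely generated over $\mathbb R$. Let $e_1,\dots,e_m$ be a transcendence basis of $E/\mathbb R$. Order it so that $e''=(e_{c+1},\dots,e_m)$ is a transcendence basis of $E(x)/\mathbb R(x)$.

The derivations $\xi_{s+1},\dots,\xi_n$ kill $E$ and are independent on $x$. Hence
$$n-c=\operatorname{trdeg}(E(x)/E)\ge n-k,$$
so $c\le k$.

Put $K=EF(Z)$. In $\Omega_{K/\mathbb R}$ there is an identity
$$dZ-\sum_i\Gamma_iZ\,dx_i=\sum_{j=1}^mR_j\,de_j,\tag{2}$$
with matrices $R_j$ over $K$. It shows that $\Omega_{K/E(x)}=0$. So $K=\mathbb R(x,e'',\lambda)$, where $\lambda$ is a root of an irreducible polynomial $P(x,e'',T)$.

Choose a finitely generated $\mathbb R$-algebra $\mathcal O\subset K$ containing $x$, the $e_j$, and the entries of $Z^{\pm1}$, $\Gamma_i$ and $R_j$, such that (2) holds in $\Omega_{\mathcal O/\mathbb R}$.

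Take $x_0$ outside a suitable proper analytic subset of $B$. The implicit function theorem gives a Nash root $\lambda^*(x)$ of $P(x,e''(x_0),T)$ with $\lambda^*(x_0)=\lambda(x_0)$. The substitution
$$(x,e'',\lambda)\mapsto(x,e''(x_0),\lambda^*)$$
defines an $\mathbb R[x]$-algebra homomorphism $a\mapsto a^*$ from $\mathcal O$ to Nash germs at $x_0$, with $a^*(x_0)=a(x_0)$. It fixes the entries of the $\Gamma_i$. Indeed, each entry and its image satisfy the same polynomial over $\mathbb R[x]$ and agree at $x_0$, which we take outside the zero set of the discriminant.

Put $Q=Z^*$ and $v=(e_1^*,\dots,e_c^*)$. Apply the homomorphism to (2) and pass to ordinary differentials. Using $\partial_iZ=\Gamma_iZ$, we get
$$d^{\rm an}(Z^{-1}Q)=Z^{-1}\sum_{j\le c}R_j^*\,d^{\rm an}v_j.$$
So near every point where $v$ has locally constant rank, $Z^{-1}Q$ is an analytic function of $v$. ∎

## 6. Proof of Theorem 2

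**1 implies 2.** Take the $u_\nu$ and $J_j$ of Proposition 9, and put $\mathfrak a_\nu=\mathfrak g(I_{u_\nu})$. Let $\pi:\mathfrak g\to\mathfrak s$ be a simple quotient with $\pi(\mathfrak n)=0$ and $\mathfrak s\not\cong\mathfrak{sl}_2(\mathbb R)$. We claim that $\pi(\mathfrak a_\nu)=0$ for some $\nu$.

Suppose not. The $\mathfrak a_\nu$ are ideals, so $\pi(\mathfrak a_\nu)=\mathfrak s$ for all $\nu$. Let $\mathfrak s'$ be any simple factor of a Levi subalgebra of $\mathfrak g$ that maps onto $\mathfrak s$. Then $\mathfrak s'\subset\mathfrak a_\nu+\operatorname{rad}\mathfrak g$. So the image of $\mathfrak s'$ in $\mathfrak g/\mathfrak a_\nu$ is solvable, and therefore zero. Thus $\mathfrak s'\subset\mathfrak a_\nu$ for every $\nu$. Since $[\mathfrak s',\mathfrak s']=\mathfrak s'$, Proposition 10 gives $\mathfrak s'\subset\mathfrak g(J_0)$.

If $\mathfrak s'\subset\mathfrak g(J_{j-1})$, then $\mathfrak s'\cap\mathfrak g(J_j)$ is a subalgebra of codimension at most one in $\mathfrak s'$, by Lemma 7. By Lie's theorem it is all of $\mathfrak s'$. By induction $\mathfrak s'\subset\mathfrak g(J_l)$, so $\mathfrak s'$ kills $f$ by Lemma 7.

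The span of all such $\mathfrak s'$ is stable under inner automorphisms, so it is an ideal. It kills $f$, so it lies in $\mathfrak n$. This contradicts $\pi(\mathfrak n)=0$ and proves the claim.

For this $\nu$, we have $\theta_w\in I_{u_\nu}$ whenever $w$ vanishes on $\ker\pi$. By (1),
$$\delta Z=Z\sum_\alpha\operatorname{ad}(\pi D_\alpha)\,\theta^\alpha$$
has entries in $I_{u_\nu}$, so Proposition 11 applies. There are finitely many simple quotients, so one ball works for all of them.

**2 implies 1.** Work on the given ball. Call an element of $L$ *good* if it is $\mathcal P_k$-definable near every point of a dense open set. The good elements form a subfield that is algebraically closed in $L$.

Let $\mathfrak k\supset\mathfrak n$ be the intersection of the kernels of those simple quotients of $\mathfrak g/\mathfrak n$ that are not $\mathfrak{sl}_2(\mathbb R)$. If there are none, put $\mathfrak k=\mathfrak g$. The corresponding adjoint matrices have good entries by hypothesis. By Lemma 5, every element killed by $\mathfrak k$ is good.

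Both $\mathfrak k$ and $\mathfrak n$ are algebraic subalgebras. The first belongs to the kernel of an adjoint action. The second belongs to the intersection of the conjugates of the stabilizer of $f$. There is a chain of algebraic subalgebras
$$\mathfrak k=\mathfrak k_0\supset\mathfrak k_1\supset\dots\supset\mathfrak k_m=\mathfrak n,$$
each of codimension one in the preceding one. To construct it, note that $\mathfrak k/\mathfrak n$ modulo its radical is a product of copies of $\mathfrak{sl}_2(\mathbb R)$. Replace these one at a time by their upper triangular subalgebras. What remains is solvable. A nontrivial connected solvable linear algebraic group over $\mathbb R$ has a quotient $\mathbb G_a$, $\mathbb G_m$ or $\mathrm{SO}_2$, so the chain can be completed.

Let $L_j\subset L$ be the subfield killed by $\mathfrak k_j$. It is stable under the $\partial_i$. By the Galois correspondence, $\operatorname{trdeg}(L_j/L_{j-1})=1$.

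Suppose $L_{j-1}$ is good, and choose $\eta\in L_j$ transcendental over it. Each $\partial_i\eta$ is algebraic over $L_{j-1}(\eta)$. Near each point of a dense open set, the implicit function theorem gives $\nabla\eta=G(x,\eta)$ with $G$ analytic and $\mathcal P_k$-definable. By (O4), $\eta$ is good, and hence so is $L_j$. By induction $L_m$ is good, and $f$ is a tuple from $L_m$. ∎

## 7. Applications

### Holomorphic systems

Let $U$ be a holomorphic fundamental matrix, on a ball in $\mathbb C^n$, of a system over a finite extension of $\mathbb C(z)$. Let $N$ be its Picard–Vessiot field, and let $\mathfrak h$ be the complex Lie algebra of its Galois group. The real matrix
$$Y=\begin{pmatrix}\operatorname{Re}U&-\operatorname{Im}U\\ \operatorname{Im}U&\operatorname{Re}U\end{pmatrix}$$
solves a system with algebraic coefficients in $2n$ real variables. We may take $L(i)=N\overline N$.

The fields $N$ and $\overline N$ are linearly disjoint over $\mathbb C$, by Lemma 6 applied to the $\partial/\partial z_i$. The map $D\mapsto D\otimes1+1\otimes\overline D$ therefore embeds $\mathfrak h$ in $\mathfrak g$. Comparing transcendence degrees shows that
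$$\mathfrak g\text{ is }\mathfrak h\text{ regarded as a real Lie algebra.}\tag{3}$$
So the simple quotients of $\mathfrak g$ are complex simple Lie algebras. None of them is $\mathfrak{sl}_2(\mathbb R)$.

**Lemma 12.** *In this situation, no simple quotient $\pi$ comes from one real variable.*

*Proof.* Suppose $Z=Q\cdot(\Phi\circ v)$ with $v$ a real Nash function. Then $v$ is nonconstant. By the Galois correspondence, some $a\in N$ that is transcendental over $\mathbb C(z)$ is killed by $\ker\pi$. By Lemma 5, $\operatorname{Re}a$ and $\operatorname{Im}a$ are algebraic over $\mathbb R(x,Z)$.

Let $\Sigma$ be the level hypersurface of $v$ near a generic point. On $\Sigma$ the matrix $Z$ is Nash, and hence so are $\operatorname{Re}a$ and $\operatorname{Im}a$.

A real hyperplane spans $\mathbb C^n$ over $\mathbb C$. So there is a Nash germ $\gamma:(\mathbb R^n,0)\to\Sigma$ whose partial derivatives at $0$ are $\mathbb C$-independent. Its complexification is an algebraic local biholomorphism, and $a\circ\gamma$ is algebraic. Thus $a$ is algebraic, a contradiction. ∎

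*Proof of Theorem 3.* (a) Apply Theorem 2 to $(\operatorname{Re}f,\operatorname{Im}f)$, using (3) and Lemma 12. For both $k=0$ and $k=1$, the function $f$ is somewhere definable in $\mathcal P_k$ exactly when $\mathfrak g/\mathfrak n$ is solvable. Equivalently, the last term of the derived series of $\mathfrak h$ kills $f$. This term is invariant under the whole Galois group. So the condition says that the Picard–Vessiot field generated by the conjugates of $f$ has a Galois group with solvable identity component. That is Kolchin's criterion for $f$ to be Liouvillian (see [PS]).

(b) We use these standard facts [D, Sc]. The flat bundle is algebraic with regular singularities. The Hodge bundles are algebraic. The identity component of the Zariski closure of the monodromy group is semisimple.

So, in algebraic local coordinates on the base, the coordinates of the period map lie in $N$, and $\mathfrak h$ is semisimple. If the map is somewhere definable in $\mathcal P_1$, the proof of (a) shows that $\mathfrak h$ kills these coordinates. They are then algebraic and have finitely many branches.

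A finite-index subgroup of the monodromy group therefore fixes a point of the period domain. The stabilizer of a point is compact and the monodromy group is discrete, so the monodromy is finite. By the theorem of the fixed part [Sc], the period map is constant. ∎

*Proof of Theorem 1.* Suppose $\operatorname{Re}j$ or $\operatorname{Im}j$ is somewhere definable in $\mathcal P_1$. By the Cauchy–Riemann equations and (O4), so is $j$. Since
$$j=256\,\frac{(1-\lambda+\lambda^2)^3}{\lambda^2(1-\lambda)^2},$$
a local inverse $\tau(\lambda)$ of the modular function $\lambda$ is also somewhere definable in $\mathcal P_1$.

But $\tau$ is a ratio of two independent solutions of Legendre's equation
$$\lambda(1-\lambda)y''+(1-2\lambda)y'-\tfrac14y=0.$$
The Galois algebra of this equation is $\mathfrak{sl}_2(\mathbb C)$, and it does not kill $\tau$. This contradicts Theorem 3(a). ∎

### Hyperelliptic integrals

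*Proof of Theorem 4.* Let $X\subset\mathbb C^n$ be the set of $x$ for which $p(t)\prod(x_i-t)$ is squarefree. Over $X$, consider the genus $g$ curves
$$y^2=p(t)\prod_i(x_i-t).$$
The period matrix $U$ of the forms $t^a\,dt/y$, for $0\le a<2g$, solves the Gauss–Manin system. This system has coefficients in $\mathbb R(x)$ and regular singularities. Its Galois group is therefore the Zariski closure of the monodromy group. This closure is $\mathrm{Sp}_{2g}(\mathbb C)$, already when only $x_1$ varies [KS, §10.1].

For the real statement, take a real fundamental matrix on a ball in $X\cap(1,\infty)^n$. Then $h\in L$, and $\mathfrak g$ is a real form of $\mathfrak{sp}_{2g}(\mathbb C)$. For the complex statement, use (3). In both cases $\mathfrak g$ is simple and is not $\mathfrak{sl}_2(\mathbb R)$.

The map $\gamma\mapsto\int_\gamma dt/y$, from complex homology to germs of functions, is nonzero and equivariant. By irreducibility it is injective. The function $2h$ is the image of a nonzero class, and the standard representation of $\mathfrak{sp}_{2g}$ has no nonzero invariant vector. So $\mathfrak g$ does not kill $h$, and $\mathfrak n=0$.

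Suppose $h$ is somewhere definable in $\mathcal P_k$, where $k$ is less than the real dimension of the ball. Theorem 2 gives $Z=Q\cdot(\Phi\circ v)$ on a subball, with $v$ a Nash map to $\mathbb R^k$. Through a generic point there is a nonconstant Nash arc on which $v$ is constant. Along this arc $Z$ is Nash. By Lemma 5, the entries of $U$ are algebraic over $\mathbb C(x,Z)$, where $x$ now denotes the real coordinates. So they are algebraic along the arc.

The arc lies on an irreducible complex algebraic curve $C\subset X$. By analytic continuation $U$ is algebraic on $C$, so the monodromy over the smooth locus of $C$ is finite. On a finite cover, the period map becomes a holomorphic map from a quasi-projective curve to Siegel space. Siegel space is biholomorphic to a bounded domain, so this map is constant. By Torelli's theorem, the fibres over the smooth locus of $C$ are all isomorphic.

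However, a hyperelliptic curve determines its branch set up to a Möbius transformation, and all our branch sets contain $0$, $1$ and $\infty$. So each isomorphism class occurs at only finitely many points of $X$. This is a contradiction. ∎
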